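\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Serrin's torsion problem in domains with one end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an analytic domain of $\RR^3$, diffeomorphic to a half-space, in which the torsion equation $\De u=1$ has a bounded negative solution with zero Dirichlet and constant Neumann data. We also find such a domain bounded by an annulus of revolution that lies in no cylinder. Hence the theorems of Meeks and of Korevaar, Kusner and Solomon on constant mean curvature surfaces fail for Serrin's original problem. In the opposite direction, we prove the analogue of Meeks' theorem, in every dimension, for domains of subquadratic volume growth.
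\end{abstract}

\keywords{Serrin's overdetermined problem, torsion equation, unbounded domains, integral identities, degree theory}
\subjclass[2020]{Primary 35N25; Secondary 35R35, 53A10, 47H11}

\maketitle

\section{Introduction}

By the theorem of Serrin \cite{Se,We}, the ball is the only bounded domain whose torsion function has constant normal derivative. Much subsequent work measures how much of this rigidity survives when a hypothesis is weakened. For instance, Dipierro, Poggesi and Valdinoci \cite{DPV} allow the equation to be unknown in part of the domain. Here we give up boundedness, and we ask what the topology of the domain still forces.

\subsection{Statement of the problem and main results}

We call \emph{Serrin domain} a connected open set $\Om\subset\RR^N$, lying locally on one side of its smooth boundary $\Ga\ne\varnothing$, for which there is $u\in C^2(\ol\Om)$ with
\begin{equation}\label{eq:serrin}
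\begin{cases}
\De u=1,\quad u<0&\text{in }\Om,\\
u=0,\quad u_\nu=1&\text{on }\Ga.
\end{cases}
\end{equation}
Here $\nu$ is the outer unit normal. The function $u$ is automatically bounded, by Lemma~\ref{lem:universal}.

The study of unbounded Serrin domains has been guided by properly embedded surfaces of nonzero constant mean curvature in $\RR^3$. Meeks \cite{Me} proved that every annular end of such a surface stays at bounded distance from a half-line, and that a surface of finite topology cannot have exactly one end. Korevaar, Kusner and Solomon \cite{KKS} showed that one with two ends is a Delaunay surface. Ros and Sicbaldi \cite{RS} carried Meeks' theorem over to a class of planar overdetermined problems that includes \eqref{eq:serrin}, and left the higher-dimensional case open.

Our main result shows that for \eqref{eq:serrin} the analogy breaks down as soon as $N=3$.

\begin{thm}\label{MAIN}
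Let $a=0$ or $a\ge1$. There is $\rho_a>0$ such that, for every $\rho\ge\rho_a$, there exists exactly one continuous function $\Phi:[\rho,\infty)\to[0,3]$ with
$$\Phi(\rho)=0,\qquad \Phi>0\ \text{ in }(\rho,\infty),\qquad \lim_{r\to\infty}\Phi(r)=1,$$
for which
\begin{equation}\label{eq:domain}
\Om_{a,\rho}:=\big\{(r\cos\theta,\,r\sin\theta,\,a\theta+z):\ r>\rho,\ \theta\in\RR,\ |z|<\Phi(r)\big\}
\end{equation}
is a Serrin domain. Its boundary is real analytic.
\end{thm}

For $a\ge1$ the domain is a thickened half-helicoid, whose two faces join along a rounded helical rim. For $a=0$ it is a deformed slab with a round hole.

\begin{cor}\label{COR}
\begin{enumerate}[(i)]
\item For every $N\ge3$ there is a Serrin domain in $\RR^N$ whose closure is diffeomorphic to a closed half-space. Its boundary is a properly embedded copy of $\RR^{N-1}$.
\item There is a Serrin domain in $\RR^3$ bounded by a properly embedded annulus of revolution, neither of whose ends stays at bounded distance from a line.
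\end{enumerate}
\end{cor}

Meeks' theorem does survive if the domain grows slowly. Following \cite{RS}, a \emph{solid cylindrical end} of $\Om$ is a closed set $E\subset\ol\Om$, homeomorphic to $\ol B{}^{N-1}\times[0,\infty)$, whose boundary relative to $\ol\Om$ corresponds to $\ol B{}^{N-1}\times\{0\}$.

\begin{thm}\label{MAIN-DUE}
Let $N\ge2$ and let $\Om\subset\RR^N$ be an unbounded Serrin domain with
\begin{equation}\label{eq:growth}
\liminf_{R\to\infty}R^{-2}\,|\Om\cap B_R|=0.
\end{equation}
Then every solid cylindrical end of $\Om$ stays at bounded distance from a half-line. If $\ol\Om$ is the union of a compact set and of $m$ disjoint solid cylindrical ends, then $m\ge2$. If $m=2$, then $\Om$ is contained in a cylinder.
\end{thm}

In the last case $\Om$ is rotationally symmetric, by \cite{RS}. The domains of Corollary~\ref{COR}(i) have a single solid cylindrical end, which lies in no cylinder. So \eqref{eq:growth} cannot be dropped when $N\ge3$.

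\subsection{Comments on the results and on earlier work}

Berestycki, Caffarelli and Nirenberg \cite{BCN} asked for a classification of the domains with connected complement that carry bounded positive solutions of overdetermined problems for $\De u+f(u)=0$. Periodic perturbations of cylinders were found by Sicbaldi \cite{Si} for linear $f$, and by Fall, Minlend and Weth \cite{FMW} for \eqref{eq:serrin}. In the plane, Cerezo, Fern\'andez and Mira \cite{CFM} constructed a family of periodic Serrin domains joining the strip to a chain of tangent disks, and Hauswirth and Mira \cite{HM} showed that all Serrin bands are unduloidal. Weakly stable solutions are studied by Eichmair and Koerber \cite{EK}.

Domains with the topology of a half-space tend to be rigid. See Farina and Valdinoci \cite{FV} for epigraphs in low dimension. Ros, Ruiz and Sicbaldi \cite{RRS} proved that a planar domain with unbounded connected boundary, carrying a bounded positive solution with nonzero Neumann datum, is a half-plane. On the other hand, Del Pino, Pacard and Wei \cite{DPW} found nontrivial epigraphs for $N\ge9$ and nonlinearities of Allen--Cahn type. Their solutions are modelled on a solution in a half-space. Problem \eqref{eq:serrin} has no such solution, and our domains are not small perturbations of any single model: their cross-sections pass from a disk to a strip.

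The planar family of \cite{CFM} is the intuition behind the construction, but we prove the few planar facts that we need. The radius $\rho_a$ comes from a compactness argument and is not explicit. For $a\ge1$ the volume of $\Om_{a,\rho}\cap B_R$ grows like $R^3$, and we do not know the optimal exponent in \eqref{eq:growth}.

\subsection{Organization of the paper}

Section~\ref{S:mot} describes the mechanism informally, and Section~\ref{S:not} reduces \eqref{eq:serrin} to two variables. Section~\ref{S:id} contains the integral identities. Sections~\ref{S:per}, \ref{S:plan} and~\ref{S:slab} give a priori estimates for a family of truncated problems. We solve these by degree theory in Section~\ref{S:ex}, where Theorem~\ref{MAIN} is proved. Section~\ref{S:meeks}, which is independent of the others, proves Theorem~\ref{MAIN-DUE}.

\section{Models and motivations}\label{S:mot}

This section is heuristic and is not used in the proofs.

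Serrin domains are equilibria for the torsional rigidity under a volume constraint, so each cross-section transmits a force. A round tube is under tension. If it is bent into a circle or a helix, it is pulled towards the axis and cannot be in equilibrium by itself.

It can, however, be joined along its whole length to a second tube, further from the axis, by a thin neck. The second tube is held by a third through a wider neck, and so on. The tension accumulates and the necks widen, until the tubes merge into a slab that carries the force to infinity. This last step has no counterpart for mean curvature, since a slab solves \eqref{eq:serrin} although its boundary is flat.

\section{Notation}\label{S:not}

Fix $a$ as in Theorem~\ref{MAIN}. In Sections~\ref{S:not}--\ref{S:ex}, the letters $C,c$ denote positive constants depending only on $a$. We assume $\rho\ge\rho_a$, and we enlarge $\rho_a$ finitely many times.

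In cylindrical coordinates $(r,\theta,x_3)$ set
$$z:=x_3-a\theta,\qquad \sigma(r):=\frac r{\sqrt{r^2+a^2}},\qquad s:=\int_\rho^r\frac{d\tilde r}{\sigma(\tilde r)}.$$
We regard $r$ as a function of $s\ge0$, and primes denote derivatives in $s$. For a function $u(s,z)$, the operators of $\RR^3$ are given by
$$\sigma^2\De u=\frac\sigma r\Big(\frac r\sigma u_s\Big)_s+u_{zz},\qquad \sigma^2|\na u|^2=u_s^2+u_z^2.$$
We put $u=-\sigma v$. Applied to functions of $(s,z)$, the symbols $\De$ and $\na$ will from now on be the flat operators in these two variables. Then \eqref{eq:serrin} in the domain \eqref{eq:domain} is the case $t=1$ of
\begin{equation}\label{eq:P}
\begin{cases}
\cL v:=\De v+bv_s+qv=-f,\quad v>0&\text{in }D:=\{|z|<\phi(s)\},\\
v=0,\quad|\na v|=1&\text{on }\{|z|=\phi(s)>0\},
\end{cases}
\end{equation}
where $\phi(s)=\Phi(r(s))$ and, for a homotopy parameter $t\in[0,1]$,
$$b:=t\,\frac{r^2+2a^2}{(r^2+a^2)^{3/2}},\qquad q:=t\,\frac{a^2(a^2-2r^2)}{(r^2+a^2)^3},\qquad f:=1-t(1-\sigma).$$
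We have $r'\le1$, $f\le1$ and
\begin{equation}\label{eq:coef}
\begin{gathered}
r'=1+O(r^{-2}),\qquad b=\frac tr\big(1+O(r^{-2})\big),\\
|b'|+|f-1|+r|f'|+r^2|q|+r^3|q'|\le Ct\,r^{-2}.
\end{gathered}
\end{equation}

Given $L>0$, we restrict $r,q,f,b$ to $[0,L]$. We extend $r,q,f$ to even $2L$-periodic functions, and $b$ to an odd one. A \emph{periodic solution} is a solution $(\phi,v)$ of \eqref{eq:P}, of class $C^{2,1/2}$ up to the boundary, that is even and $2L$-periodic in $s$ and has $0<\phi\le3$. Since $v_s$ vanishes where $b$ jumps, the product $bv_s$ is Lipschitz.

We extend $v$ by zero outside $D$, and write
$$D^+:=D\cap\{z>0\},\qquad U(s):=v(s,0).$$
The \emph{axis} is the line $z=0$. The \emph{strip} is the solution $\phi\equiv1$, $v_0:=(1-z^2)^+/2$ of the problem with $t=0$. An integral with no domain indicated is taken in $z$ over $(-\phi(s),\phi(s))$.

\section{Integral identities}\label{S:id}

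Let $Q:=1-2fv-qv^2$, and consider the following functions of $s$:
$$X:=\int v_s^2,\qquad Y:=\int v,\qquad p:=2\int v_s(zv_z-v),$$
$$\tau:=\int(v_z^2-v_s^2+Q),\qquad \cE:=\frac4{3f}-\tau.$$
The quantity $\tau$ is the tension of Section~\ref{S:mot}, and plays the role of the force in \cite{KKS}. The identities below are of Rellich--Pohozaev type, as are those in \cite{DPV}.

\begin{lem}\label{lem:id}
For a solution of \eqref{eq:P}, on any interval where $\phi>0$ and the coefficients are smooth,
\begin{align}
\tau'&=2bX-2f'Y-q'\int v^2,\label{eq:tau}\\
p'+bp&=-4X-\tau+2fY+2q\int v^2,\label{eq:p}\\
\cE&=X-\int(v_z+fz)^2+\frac2{3f}(f\phi-1)^2(f\phi+2)+q\int v^2.\label{eq:E}
\end{align}
\end{lem}

\begin{proof}
Since $\na v=-\nu$ on $\pa D$, the fields
$$\Xi:=(v_z^2-v_s^2+Q,\,-2v_sv_z),\qquad \Upsilon:=(-2v_sv_z,\,v_s^2-v_z^2+Q)$$
are tangent to $\pa D$. By the equation,
$$\dv\Xi=2bv_s^2-2f'v-q'v^2,\qquad \dv\Upsilon=2bv_sv_z.$$
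The first formula gives \eqref{eq:tau}. Let $Z:=\int v_z^2$, $p_1:=2\int zv_sv_z$ and $p_2:=\int vv_s$. The divergence theorem for $z\Upsilon$ and $v\na v$ gives
$$p_1'+bp_1=2Z-2X-\tau,\qquad p_2'+bp_2=X+Z-fY-q\int v^2.$$
As $p=p_1-2p_2$, this proves \eqref{eq:p}. Finally, with $w:=v-(1-f^2z^2)/(2f)$,
$$v_z^2+1-2fv=2f^2z^2-2f(zw)_z+w_z^2,$$
and $w=(f^2\phi^2-1)/(2f)$ for $z=\pm\phi$. Integration in $z$ gives \eqref{eq:E}.
\end{proof}

\section{Some estimates on periodic solutions}\label{S:per}

The estimates of this section do not depend on $t$, $L$ or $\rho$.

\begin{lem}\label{lem:reg}
A periodic solution is even in $z$, has $v_z<0$ in $\ol D\cap\{z>0\}$, and satisfies $v+|\na v|\le C$. For every $\delta>0$, the local $C^{2,3/4}$ norms of $\phi$ on $\{\phi>\delta\}$, and of $v$ on the corresponding part of $\ol D$, are bounded in terms of $a$ and $\delta$.
\end{lem}

\begin{proof}
\emph{Step 1: the gradient.} By \eqref{eq:coef}, both $\cL$ and $\cL+b'$ send $10-z^2$ to a function not larger than $-1$. Hence they obey the maximum principle in $|z|\le3$. This gives the evenness of $v$, the bound $v\le10$, and the sign and boundedness of $v_z$. For $0<s<L$ we have $(\cL+b')v_s=-f'-q'v$, with $|v_s|\le1$ on the boundary. So $v_s$ is bounded too. It follows that $G:=\De v$ satisfies
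$$|G|\le C,\qquad|\na G|\le C(1+|\na^2v|).$$

\emph{Step 2: an integral bound.} We use the angle of the gradient, in the spirit of the planar Liouville argument of \cite{GG}. In $D^+$ let $\vartheta:=\arctan(v_s/v_z)$ and
$$j:=|\na v|^2\na\vartheta=v_z\na v_s-v_s\na v_z.$$
Then $\dv j=v_zG_s-v_sG_z$. Also $j\cdot\nu=0$ on $\pa D$, because $|\na v|$ is constant there. If $T$ is a unit vector orthogonal to $\na v$, then $|\na v||\na\vartheta|=|\na^2v\,T|$. Hence
$$|\na^2v|^2\le3|\na v|^2|\na\vartheta|^2+2G^2.$$
We test the equation for $j$ with $\vartheta\psi^2$, where $\psi$ is Lipschitz with compact support in $\{z>0\}$. Since $\vartheta$ and $\na v$ are bounded, Young's inequality yields
\begin{equation}\label{eq:cacc}
\int_D|\na^2v|^2\psi^2\le C\int_D\big(|\na\psi|^2+\psi^2\big).
\end{equation}

\emph{Step 3: the Hessian.} Let $M$ be the maximum of $z|\na^2v|$, attained at $x_0=(s_0,z_0)$. Suppose that $M$ is large, and put
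$$\lambda:=M/z_0\ge M/3,\qquad \tilde v(y):=\lambda v(x_0+y/\lambda).$$
Then $|\na^2\tilde v(0)|=1$. In $\{\tilde v>0\}\cap B_{M/2}$ we have $|\na^2\tilde v|\le2$ and $|\na\De\tilde v|\le C$.

The free boundary of $\tilde v$ therefore has curvature at most $2$. Along each inner normal, $\tilde v\ge d-d^2>0$ at distance $d\in(0,1)$. So every boundary arc has a one-sided collar of fixed width inside $\{\tilde v>0\}$. In these collars, the partial hodograph transform and Schauder theory \cite{KN,Li} bound $\tilde v$ in $C^{2,3/4}$. Interior estimates apply elsewhere. Consequently
$$\int_{D\cap B_{1/\lambda}(x_0)}|\na^2v|^2=\int_{\{\tilde v>0\}\cap B_1}|\na^2\tilde v|^2\ge c.$$
Take in \eqref{eq:cacc} the logarithmic cutoff between the radii $1/\lambda$ and $\sqrt M/\lambda$. This gives $c\le C/\log M+C/M$, so $M\le C$. The same reasoning now provides uniform collars and $C^{2,3/4}$ bounds for $v$ at heights $z\ge\delta$.

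\emph{Step 4: the slope.} The function $w:=-v_z$ satisfies $|\De w|\le C(|\na w|+w)$ in $D^+$. On the upper boundary, $w=\nu_z$ and $w_\nu=-v_{\nu\nu}w$. Suppose that $\nu_z\to0$ for a sequence of solutions, at boundary points of height at least $\delta$. Translate these points to $s=0$, and parametrize the boundaries by arclength from them.

By Step 3 we obtain a limit curve with a one-sided collar, defined as long as it stays in $\{z>0\}$. We also obtain a limit $w\ge0$ satisfying the same relations. At a point of the curve where $w=0$ we have $w_\nu=0$, so $w$ vanishes nearby by Hopf's lemma. Hence the whole curve is vertical, which contradicts $\phi\le3$.

Thus $|\phi'|$ is bounded on $\{\phi>\delta\}$. Step 3 and interior estimates near the axis complete the proof.
\end{proof}

\begin{cor}\label{cor:comp}
Every sequence of horizontal translates of periodic solutions has a subsequence along which $\phi_n$ and $v_n$ converge locally uniformly. If $(\phi,v)$ is the limit, the convergence is locally $C^2$ up to the boundary over $\{\phi>0\}$. Moreover $\{\phi>0\}=\{U>0\}$, and $\phi$ vanishes identically on no interval.
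\end{cor}

\begin{proof}
By Lemma~\ref{lem:reg}, the functions $v_n$ are uniformly Lipschitz, and so are the functions $\max\{\phi_n,\delta\}$ for each $\delta$. This gives the convergence. Where $\phi>0$, we have $v_z\le0$ for $z>0$ and $v_z<0$ at the upper boundary, so $U>0$. Finally, integrating $\De v_n$ over $D_n\cap\{s_1<s<s_2\}$ gives
$$2(s_2-s_1)\le C\int_{s_1}^{s_2}\phi_n\,ds+C\phi_n(s_1)+C\phi_n(s_2),$$
which passes to the limit.
\end{proof}

The next estimate says that the necks cannot close as one moves outwards.

\begin{lem}\label{lem:neck}
Consider a periodic solution and let $\ve:=U(0)$. If $\ve\le1/4$, then
\begin{equation}\label{eq:neck}
C\phi(s)\ge\ve+\int_0^sbX\,d\tilde s\qquad\text{for }0\le s\le L.
\end{equation}
If $t=0$ and $\ve<1/2$, then $C\phi\ge\ve(1-2\ve)$.
\end{lem}

\begin{proof}
We have $\int v^2\le CY$ and $\int z^2v_z^2\le C\int|zv_z|=CY$. Hence $|p|\le C(X+Y)$. Let $\lambda:=tr^{-2}$ and $W:=\tau+\lambda p$. By \eqref{eq:tau} and \eqref{eq:p},
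$$W'+\lambda W=(2b-4\lambda)X+2(\lambda f-f')Y+(2\lambda q-q')\int v^2+(\lambda'-b\lambda+\lambda^2)p.$$
For large $\rho$, \eqref{eq:coef} then gives
$$W'+\lambda W\ge(2b-Ctr^{-2})X+(2tr^{-2}-Ctr^{-3})Y\ge bX.$$
On $s=0$ we have $v_s=0$, $v\le\ve$ and $\phi(0)\ge c\ve$. So $W(0)\ge\int Q\ge c\ve$ in the first case, and $W(0)\ge c\ve(1-2\ve)$ in the second. Since $\int_0^L\lambda\,ds\le C$ and $|W|\le C\phi$, both claims follow.
\end{proof}

\section{Some estimates on planar solutions}\label{S:plan}

A \emph{planar solution} is a limit, as in Corollary~\ref{cor:comp}, of periodic solutions recentred at points $s_n$ with $t_n/r_n(s_n)\to0$. Over $\{\phi>0\}$ it solves \eqref{eq:P} with $b=q=0$ and $f=1$. By the strong maximum principle, $v_z<0$ in $D^+$.

The class of planar solutions is closed under horizontal translations and reflections. It is sequentially compact, by a diagonal argument, and it contains all periodic solutions with $t=0$. Notice that $\phi$ may have zeros.

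\begin{lem}\label{lem:height}
A planar solution satisfies $|\na v|^2+v\le1$ and $\phi\le2$.
\end{lem}

\begin{proof}
Weinberger's function $P:=|\na v|^2+v$ is bounded and subharmonic \cite{We}. Each component of $D$ lies in a strip, and $P=1$ on its boundary except for at most two points. Hence $P\le1$. On $\pa D$ this gives $0\le P_\nu=-2v_{\nu\nu}-1$.

The harmonic function $\psi:=z/2+v_z$ vanishes on the axis. On the upper boundary, $\psi_\nu=\nu_z(1/2+v_{\nu\nu})\le0$. Suppose $\sup_{D^+}\psi>0$. Since $\psi\le z/2$, a maximizing sequence stays away from the axis. After passing to a limit of translates, the supremum is attained. This contradicts the strong maximum principle or Hopf's lemma. So $z\le2|v_z|\le2$ in $D^+$.
\end{proof}

The next lemma combines the sliding method \cite{BN} with a nodal argument. It shows that $U$ behaves like a solution of a second order ordinary differential equation.

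\begin{lem}\label{lem:nodal}
Let $(\phi_1,v_1)$ and $(\phi_2,v_2)$ be planar solutions.
\begin{enumerate}[(i)]
\item Every component of $\{v_1>v_2\}$ meets the axis.
\item If $U_1(s_0)=U_2(s_0)>0$ and $U_1'(s_0)=U_2'(s_0)$, then the two solutions agree over the component of $\{\phi_1>0\}$ that contains $s_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that a component $\cN$ lies in $\{z>0\}$. With $e:=(0,1)$, let
$$h:=\sup\{k>0:\ v_1(x+ke)>v_2(x)\text{ for some }x\in\cN\}\in(0,3].$$
Then $v_1(\cdot+he)\le v_2$ in $\cN$. Take points $x_n\in\cN$ that approach the supremum, translate them to $s=0$, and pass to the limit, keeping the notation. We obtain $x_*=(0,z_*)$ with
$$z_*\ge0,\qquad z_*+h\le\phi_1(0),\qquad v_1(x_*)>v_1(x_*+he)\ge v_2(x_*).$$
By uniform convergence, a fixed disk $B$ centred at $x_*$ lies in the translates of $\cN$ for large $n$. Thus $z_*>0$, and $v_1(\cdot+he)\le v_2$ in $B$, with equality at $x_*$.

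The difference of these two functions is harmonic in $(D_1-he)\cap B\subset D_2$. If $x_*$ is interior to this set, the difference vanishes near $x_*$ by the strong maximum principle. Otherwise the two free boundaries are tangent at $x_*$ and the gradients agree there, so Hopf's lemma gives the same conclusion in $D_1-he$. By analyticity, $v_1(0,z+h)=v_2(0,z)$ for $|z|<z_*$. Then $\pa_zv_1(0,h)=\pa_zv_2(0,0)=0$, a contradiction.

(ii) Let $w:=v_1-v_2$ and $x_0:=(s_0,0)$. By analyticity it suffices to show that $w\equiv0$ near $x_0$. Suppose not. Since $w$ is even in $z$, its leading term at $x_0$ is a multiple of $\operatorname{Re}(s-s_0+iz)^k$ with $k\ge2$. After exchanging the solutions if necessary, $w>0$ on a short ray from $x_0$ at angle $\pi/k$, and $w<0$ on short rays at angles $0$ and $2\pi/k$.

By (i), the first ray can be continued within $\{w>0\}$ to a simple arc that ends at its first return to the axis. This arc and its mirror image form a Jordan curve in $D_1$, on which $w\ge0$. The interior of the curve lies in $D_1$ and contains one of the two negative rays. Thus a component of $\{w<0\}$ is bounded and contained in $D_1\cap D_2$. There $w$ is harmonic with zero boundary values, which is impossible.
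\end{proof}

\begin{lem}\label{lem:strip}
A planar solution is the strip in each of the following cases:
\begin{enumerate}[(i)]
\item $U\ge1/2$ everywhere, or $U\le1/2$ everywhere;
\item $\phi(s)\to1$ as $s\to+\infty$, or as $s\to-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $U\le1/2$. Lemma~\ref{lem:nodal}(i) gives $v\le v_0$, so $\phi\le1$. Where $\phi>0$, the equation yields
$$Y''=2\sqrt{1+\phi'^2}-2\phi\ge0.$$
As $Y\ge0$ is continuous and vanishes elsewhere, it is convex on $\RR$. Being bounded and not identically zero, it is a positive constant. Hence $\phi\equiv1$.

Let $U\ge1/2$. Now $w:=v-v_0\ge0$ is harmonic for $|z|<1$. On $z=1$, Lemma~\ref{lem:height} gives $w_z\ge1-\sqrt{1-w}\ge w/2$. Choose $\kappa>0$ with $\kappa\tanh\kappa=1/2$, and set
$$y(s):=\int_{-1}^1w\cosh(\kappa z)\,dz\ge0.$$
Two integrations by parts give $y''\le-\kappa^2y$. A nonnegative concave function on $\RR$ is constant, so $y\equiv0$ and $v=v_0$.

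(ii) By \eqref{eq:tau}, $\tau$ is constant on the unbounded component of $\{\phi>0\}$ under consideration. It equals $4/3$, its value for the strip. Since $|\tau|\le C\phi$, this component is all of $\RR$.

Apply Lemma~\ref{lem:nodal}(ii) to $v$ and its reflections. It shows that the solution is symmetric about every critical point of $U$. If there are two such points, the solution is periodic, and hence it is the strip. Otherwise $U$ is monotone near $\pm\infty$. Limits of translates at either end then have constant $U$, so they are the strip by (i). Thus $U\to1/2$ at both ends, and $U$ has at most one critical point. It follows that $U-1/2$ does not change sign, and (i) applies.
\end{proof}

\section{Some estimates near the strip}\label{S:slab}

We shall label periodic solutions by the number of zeros of $U-1/2$. To keep this number constant along a homotopy, we must control oscillations whose amplitude tends to zero as $r$ grows. We measure the amplitude by the continuous function
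$$A(s):=\max_{\tilde s\in\RR}\,e^{-|s-\tilde s|/4}\,|\phi(\tilde s)-1|.$$

Let $w:=v-(1-z^2)/2$ in $D$. For a periodic solution,
\begin{equation}\label{eq:w}
\begin{cases}
\De w+bw_s=1-f-qv=O(tr^{-2})&\text{in }D,\\
w=(\phi^2-1)/2,\quad 2zw_z-|\na w|^2=2w&\text{on }\pa D.
\end{cases}
\end{equation}
The function $\psi:=\cosh((s-s_0)/4)\cos(z/2)$ is positive for $|z|\le3$, and $\De\psi+b\psi_s\le-\psi/10$. Since $|r'/r|\le1/\rho$, comparison with multiples of $\psi$ gives, for every $s_0$,
\begin{equation}\label{eq:barrier}
|w(s,z)|\le C\big(A(s_0)+t\,r(s_0)^{-2}\big)\cosh\frac{s-s_0}4\qquad\text{in }D.
\end{equation}

Let $\mu>0$ solve $\mu\tanh\mu=1$. Then $1.1<\mu<1.3$, so that $2<\pi/\mu<3$.

\begin{lem}\label{lem:small}
There is $\eta>0$ with the following property. Suppose that a periodic solution satisfies $0<A(s)\le\eta$ and $A(s)^2\ge t\,r(s)^{-3}$ at some point $s$. Then, at that point,
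\begin{equation}\label{eq:small}
cA^2\le\cE\le CA^2,\qquad X\le\tfrac98\cE,\qquad\big|Y-\tfrac23\big|\le CA.
\end{equation}
Moreover, $U-1/2$ has at most one zero in $[s,s+1]$, counted with multiplicity, and at least one zero in $[s,s+3]$.
\end{lem}

\begin{proof}
Consider solutions with $\rho_n\to\infty$, and points $s_n$ such that $A_n:=A(s_n)$ is positive, tends to zero, and satisfies $A_n^2\ge t_nr_n(s_n)^{-3}$. It suffices to verify the conclusions along a subsequence, with fixed constants.

\emph{Step 1: linearization.} Translate $s_n$ to $0$. By Corollary~\ref{cor:comp}, the solutions converge to the strip. We read the last condition in \eqref{eq:w} as the linear oblique condition
$$\big((0,2z)-\na w_n\big)\cdot\na w_n=2w_n.$$
Its coefficients and the boundary are controlled by Lemma~\ref{lem:reg}. By \eqref{eq:barrier} and the $W^{2,p}$ estimates for oblique problems \cite{Li}, a subsequence of $w_n/A_n$ converges locally in $C^1$, up to the boundary. The limit $\omega$ is even in $z$ and satisfies
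$$\De\omega=0\ \text{ for }|z|<1,\qquad\omega_z=\omega\ \text{ on }z=1,\qquad|\omega|\le C\cosh(s/4).$$
Also $(\phi_n-1)/A_n\to\omega(\cdot,1)$.

Expand $\omega$ in the even eigenfunctions of $\pa_z^2$ with this Robin condition. They are $\cosh(\mu z)$ and the functions $\cos(\lambda z)$ with $\lambda\tan\lambda=-1$, $\lambda>0$. All such $\lambda$ exceed $\pi/2$, so the growth bound removes these modes. Hence
\begin{equation}\label{eq:mode}
\omega=\beta\cos(\mu s-\theta_0)\cosh(\mu z)\qquad\text{for some }\beta\in[0,C],\ \theta_0\in\RR.
\end{equation}

\emph{Step 2: the limit is not zero.} Let $\tilde s_n$ attain the maximum that defines $A_n$. We claim that $\tilde s_n$ is bounded. Suppose, say, that $\tilde s_n\to-\infty$. From $|\phi_n(s)-1|\le A_ne^{|s|/4}$ we get
$$\tilde A_n:=A(\tilde s_n)=|\phi_n(\tilde s_n)-1|=A_ne^{|\tilde s_n|/4}$$
and
\begin{equation}\label{eq:decay}
|\phi_n(\tilde s_n+s)-1|\le\tilde A_ne^{-s/4}\qquad\text{for }0\le s\le|\tilde s_n|.
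\end{equation}
If $\tilde A_n$ stays away from zero along a subsequence, recentring at $\tilde s_n$ gives a planar solution, different from the strip, with $\phi\to1$ at $+\infty$. This contradicts Lemma~\ref{lem:strip}(ii).

If $\tilde A_n\to0$, Step 1 applies at $\tilde s_n$, because $|r'/r|\le1/\rho_n$ gives $\tilde A_n^2\ge t_nr_n(\tilde s_n)^{-3}$. It produces a function of the form \eqref{eq:mode} with $|\omega(0,1)|=1$. By \eqref{eq:decay}, $\omega(s,1)\to0$ as $s\to+\infty$, which is absurd.

So $\tilde s_n$ is bounded, and therefore $\beta\cosh\mu\ge1$ in \eqref{eq:mode}.

\emph{Step 3: conclusion.} We have $f_n-1=o(A_n)$ and $q_n=o(A_n^2)$. The definition of $\mu$ gives
$$\mu^2\int_{-1}^1\big(\cosh^2(\mu z)+\sinh^2(\mu z)\big)\,dz=2\cosh^2\mu.$$
Therefore \eqref{eq:E} yields, at $s=0$,
$$\frac{\cE_n}{A_n^2}\to\int_{-1}^1(\omega_s^2-\omega_z^2)\,dz+2\omega(0,1)^2=\beta^2\mu^2\int_{-1}^1\cosh^2(\mu z)\,dz.$$
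The limit of $X_n/A_n^2$ is at most the same number. Also $(Y_n-2/3)/A_n\to\int_{-1}^1\omega\,dz$. This proves \eqref{eq:small}. The statement on zeros follows from the $C^1$ convergence of $(U_n-1/2)/A_n$ to $\beta\cos(\mu s-\theta_0)$.
\end{proof}

\begin{lem}\label{lem:lower}
If a periodic solution has $U(0)\le1/4$, then $A^2>r^{-3}$ everywhere.
\end{lem}

\begin{proof}
By \eqref{eq:barrier}, $A(0)\ge c$. Decreasing $\eta$ and then enlarging $\rho_a$, we may assume $A(0)>\eta>\rho^{-3/2}$. Suppose that $s_1\in(0,L]$ is the first point with $A^2=r^{-3}$. Let $s_0<s_1$ be the last point before it with $A=\eta$. On $[s_0,s_1]$ we can use \eqref{eq:small}. With \eqref{eq:tau} and \eqref{eq:coef}, this gives
\begin{align*}
\cE'&=-2bX+2f'\Big(Y-\frac2{3f^2}\Big)+q'\int v^2\\
&\ge-\tfrac94b\,\cE-Cr^{-3}A-Cr^{-5}\ge-\big(\tfrac94b+Cr^{-3/2}\big)\cE\ge-\frac{3r'}r\,\cE.
\end{align*}
So $r^3\cE$ is nondecreasing on this interval. Comparing its values at $s_0$ and $s_1$ gives $c\rho^3\eta^2\le C$, which is false for large $\rho$.
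\end{proof}

\begin{prop}\label{prop:apriori}
There is $\Lambda>0$ with the following property. Consider a periodic solution such that either $U(0)\le1/4$, or $t=0$ and $U(0)<1/2$. Then $\phi<3$. The zeros of $U-1/2$ are simple and at least $1/\Lambda$ apart, and every interval of length $\Lambda$ contains one of them.
\end{prop}

\begin{proof}
In both cases $A>0$ and $A^2\ge tr^{-3}$ everywhere. So Lemma~\ref{lem:small} applies wherever $A\le\eta$. Suppose that the statement fails with $\rho_a=\Lambda=n$, for every large $n$. Along a subsequence, one of three things happens.

First, $\phi_n(s_n)=3$. Recentring at $s_n$ gives a planar solution that violates Lemma~\ref{lem:height}.

Second, $U_n-1/2$ has two zeros, counted with multiplicity, in $[s_n,s_n+1/n]$. Then $A(s_n)>\eta$, so the planar limit at $s_n$ is not the strip. But it has $U(0)=1/2$ and $U'(0)=0$, against Lemma~\ref{lem:nodal}(ii).

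Third, $U_n-1/2$ has no zero within distance $n/2$ of $s_n$. Again $A(s_n)>\eta$, and the planar limit contradicts Lemma~\ref{lem:strip}(i).
\end{proof}

\section{Existence results and proof of Theorem~\ref{MAIN}}\label{S:ex}

From now on $\rho\ge\rho_a$ is fixed.

\subsection{The truncated problem}

\begin{thm}\label{thm:trunc}
For every integer $k\ge2$ and every $\ve_0\in(0,1/4]$, there is a periodic solution with $t=1$, $U(0)=\ve_0$ and $L\ge(k-1)/\Lambda$.
\end{thm}

\begin{proof}
\emph{Step 1: a Fredholm map.} Let $\mathcal X^j$ be the space of even $2$-periodic functions of class $C^{j,1/2}$. For $L>0$ and $\varphi\in\mathcal X^2$ with $0<\varphi<3$, put $\phi(s):=\varphi(s/L)$. Let $v$ be the periodic function with $\cL v=-f$ in $D$ and $v=0$ on $\pa D$. Define
$$\cF_{t,\ve}(\varphi,L):=\Big(|\na v|\big(L\,\cdot\,,\varphi(\cdot)\big)-1,\ U(0)-\ve\Big)\in\mathcal X^1\times\RR.$$
Transplanting the Dirichlet problem to a fixed strip shows that $\cF$ is smooth in all its variables. The jumps of $b$ cause no difficulty, because $b$ only multiplies functions that vanish on the lines of symmetry.

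To differentiate in a direction $\dot\phi$, let $h$ be the periodic harmonic function in $D$, odd in $z$, with $h=\dot\phi$ on the upper boundary. Deform $D$ by the field $(0,h)$. The material derivative $\dot v$ solves
$$\cL\dot v=2\na h\cdot\na v_z+bh_sv_z\ \text{ in }D,\qquad\dot v=0\ \text{ on }\pa D.$$
The derivative of the first component of $\cF$ is $v_zh_\nu-\dot v_\nu$. The first term is an isomorphism from $\mathcal X^2$ to $\mathcal X^1$, since $v_z\neq0$ on the boundary and the mixed problem in $D^+$ is uniquely solvable. The second term is compact, since it is bounded by the $C^{1,1/2}$ norm of $h$. So $\cF_{t,\ve}$ is Fredholm of index zero.

\emph{Step 2: the starting point.} Let $t=0$. At $\varphi\equiv1$, the linearization of the first component multiplies $\cos(\xi s)$ by $1-\xi\tanh\xi$. The Crandall--Rabinowitz theorem \cite{CR} applies at $L=k\pi/\mu$, as in \cite{FMW}. It gives a curve of periodic solutions with
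$$\phi=1-\delta\cos\frac{k\pi s}L+O(\delta^2),\qquad U=\frac12-\frac\delta{\cosh\mu}\cos\frac{k\pi s}L+O(\delta^2)\quad\text{in }C^2.$$
Fix a small $\delta>0$, and let $\ve_1\in(1/4,1/2)$ be the corresponding value of $U(0)$. The function $U-1/2$ has exactly $k$ zeros in $(0,L)$.

The curve is obtained by applying the implicit function theorem to the equation divided by $\delta$. So at our solution the differential of the first component is onto, and its kernel is tangent to the curve. Since $dU(0)/d\delta\ne0$, the solution is a regular zero of $\cF_{0,\ve_1}$.

It is also the only zero of $\cF_{0,\ve_1}$ for which $U-1/2$ vanishes exactly $k$ times in $(0,L)$. Indeed, Lemma~\ref{lem:nodal}(ii) determines $v$ from $U(0)=\ve_1$ and $U'(0)=0$. Then $L$ is the unique critical point of $U$ between the $k$-th and the $(k+1)$-th positive zero of $U-1/2$.

\emph{Step 3: continuation.} Move $(t,\ve)$ from $(0,\ve_1)$ to $(0,\ve_0)$ and then to $(1,\ve_0)$, with a smooth parametrization. Let $\Sigma$ be the set of zeros of $\cF$ over this path for which $U-1/2$ vanishes exactly $k$ times in $(0,L)$.

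By Proposition~\ref{prop:apriori} the zeros of $U-1/2$ are simple. They avoid $0$ and $L$, where $U'=0$. Hence $\Sigma$ is open and closed in the zero set of $\cF$. The same proposition gives
$$(k-1)/\Lambda\le L\le(k+1)\Lambda\qquad\text{on }\Sigma.$$
By Lemma~\ref{lem:neck}, $\varphi$ is bounded away from zero on $\Sigma$. By Lemma~\ref{lem:reg}, it is then bounded in $C^{2,3/4}$. Limits satisfy $\varphi<3$, again by Proposition~\ref{prop:apriori}. So $\Sigma$ is compact.

We conclude with Smale's degree modulo $2$ \cite{Sm}. Fredholm maps are locally proper, so $\Sigma$ has a neighbourhood on whose closure $\cF$ is proper and has no other zeros. In this neighbourhood, the preimage of a generic small value is a compact one-dimensional manifold, with boundary over the two ends of the path. By Step 2, exactly one boundary point lies over the initial end. So at least one lies over the final end. Letting the value tend to zero gives an element of $\Sigma$ with $(t,\ve)=(1,\ve_0)$.
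\end{proof}

\subsection{Passage to the limit}

Apply Theorem~\ref{thm:trunc} with $k=n$ and $\ve_0=1/n$. Then $L_n\to\infty$, and Corollary~\ref{cor:comp} gives a limit $(\phi,v)$. It solves \eqref{eq:P} with $t=1$ for $s>0$. Since $U(0)=0$, we have $\phi(0)=0$. By \eqref{eq:neck} and Fatou's lemma,
\begin{equation}\label{eq:limit}
C\phi(s)\ge\int_0^sbX\,d\tilde s\qquad\text{for }s>0.
\end{equation}
The right-hand side is positive, because $v(0,\cdot)=0$ while $v\not\equiv0$ over $(0,s)$. Hence $\phi>0$ in $(0,\infty)$.

We claim that $\phi\to1$ at infinity. By \eqref{eq:limit}, $bX$ is integrable on $(0,\infty)$, whereas $b\sim1/s$ is not. So there are points $s_j\to\infty$ with $\int_{s_j-j}^{s_j+j}X\,ds\to0$. Any planar limit at these points is independent of $s$, and so it is the strip by Lemma~\ref{lem:strip}(i). Thus $A(s_j)\to0$ and $\cE(s_j)\to0$. By \eqref{eq:tau}, $\cE'$ is integrable, and therefore $\cE\to0$ at infinity.

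The inequality $\cE\ge cA^2$ of Lemma~\ref{lem:small} passes to the limit wherever $r^{-3/2}<A<\eta$. If $A$ did not tend to zero, it would take a fixed value in $(0,\eta)$ at arbitrarily distant points. This is incompatible with $\cE\to0$, and the claim follows.

\subsection{Regularity at the rim}

Redefine $v:=0$ for $s\le0$, and let $D=\{s>0,\ |z|<\phi(s)\}$. Then $v$ is Lipschitz. In the sense of distributions,
\begin{equation}\label{eq:distr}
\De v=\mathcal H^1\llcorner\pa D+O(1),\qquad\dv(\chi_D\Xi)=O(1),
\end{equation}
where $O(1)$ denotes a bounded function and $\Xi$ is the field of Lemma~\ref{lem:id}. These formulas hold away from the origin by the divergence theorem. They extend across it by a cutoff, since $\na v$ and $\Xi$ are bounded. We claim that
\begin{equation}\label{eq:tip}
v(s,z)=s^++o(|s|+|z|)\qquad\text{at the origin.}
\end{equation}

The function $V:=v+Cs^2$ is subharmonic for $s>0$ and vanishes on $s=0$. In polar coordinates $(R,\alpha)$ let
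$$\Theta(R):=\frac1R\int_{-\pi/2}^{\pi/2}V\cos\alpha\,d\alpha,\qquad\text{so that}\qquad\frac d{dR}\Big(R^3\frac{d\Theta}{dR}\Big)=R^2\int_{-\pi/2}^{\pi/2}\De V\cos\alpha\,d\alpha\ge0$$
as distributions. Since $V$ is Lipschitz, $R^3\,d\Theta/dR\to0$ as $R\to0$. So $\Theta$ is nondecreasing and has a limit at $0$.

Let $v_*$ be a limit of the rescalings $v(R\,\cdot)/R$ along a sequence $R\to0$. Its function $\Theta$ is constant, so by the same formula $v_*$ is harmonic for $s>0$. It is Lipschitz and vanishes for $s\le0$. Hence $v_*=\ell s^+$ for some $\ell\ge0$.

Since $\mathcal H^1(\pa D\cap B_R)\ge R$, the first formula in \eqref{eq:distr} gives $\De v_*\ne0$. Thus $\ell>0$. The rescalings are then eventually positive on compact subsets of $\{s>0\}$, and converge there in $C^1$. So the rescaled fields $\chi_D\Xi$ converge boundedly almost everywhere to $(1-\ell^2,0)\chi_{\{s>0\}}$. By \eqref{eq:distr} this limit is divergence free. Hence $\ell=1$, which proves \eqref{eq:tip}.

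Now set $\Phi(r(s)):=\phi(s)$ and $u:=-\sigma v$ in $\Om_{a,\rho}$. For $a\ge1$ the function $u$ is well defined, and successive turns of the domain have disjoint closures, because $|z|\le3<\pi a$. Away from the rim $\{r=\rho,\ z=0\}$, it is a classical solution of \eqref{eq:serrin}.

Extend $u$ by zero. It vanishes in the cylinder $\{r\le\rho\}$. At a point $x_0$ of the rim, with radial unit vector $e_r$, \eqref{eq:tip} reads
$$-u(x)=\big((x-x_0)\cdot e_r\big)^++o(|x-x_0|).$$
So the condition $|\na u|=1$ holds at $x_0$ in the viscosity sense. Moreover, for every $\delta>0$, a sufficiently fine rescaling $g$ of $-u$ around $x_0$ satisfies
$$(x\cdot e_r-\delta)^+\le g\le(x\cdot e_r+\delta)^+\ \text{ in }B_1,\qquad|\De g|\le\delta\ \text{ in }\{g>0\}.$$
De Silva's theorem \cite[Theorem 1.1]{DS} states that, for a universal $\delta$, the free boundary of such a viscosity solution is a $C^{1,\alpha}$ graph in $B_{1/2}$. Analyticity follows by the hodograph transform \cite{KN}. Thus $\Om_{a,\rho}$ is a Serrin domain with analytic boundary.

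\subsection{Uniqueness}

Suppose that $\Phi_1$ and $\Phi_2$ both have the properties in Theorem~\ref{MAIN}. By Lemma~\ref{lem:universal}, the corresponding solutions are bounded, Lipschitz and determined by their domains. So they inherit the symmetries of \eqref{eq:domain}, and come from solutions $v_1,v_2$ of \eqref{eq:P} that are even in $z$. The maximum principle gives $\pa_zv_i<0$ in $D_i^+$. Since $\Phi_i\to1$, both $v_i$ tend uniformly to $v_0$ as $s\to\infty$.

The proof of Lemma~\ref{lem:nodal}(i) now applies with $\cL$ in place of $\De$. No translation is needed: by the common limit $v_0$, the maximizing sequence cannot escape to infinity.

By \cite{KN}, both functions extend analytically across the origin, where they vanish and have gradient $(1,0)$. The difference of the extensions solves $\cL w=0$. Suppose that it is not identically zero. Then its leading term is a multiple of $\operatorname{Re}(s+iz)^k$ with $k\ge2$. After exchanging the solutions if necessary, $w<0$ on a short ray at angle $0$, and $w>0$ on a short ray at angle $3\pi/(4k)<\pi/2$. Both rays lie in $D_1\cap D_2$.

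As in Lemma~\ref{lem:nodal}(ii), the positive ray extends to a symmetric Jordan curve in $D_1\cup\{0\}$ on which $v_1\ge v_2$. This curve encloses the negative ray, which contradicts the maximum principle for $\cL$. Hence $v_1=v_2$, and the proof of Theorem~\ref{MAIN} is complete.\qed

\begin{proof}[Proof of Corollary~\ref{COR}]
The smooth surface $\ol D$ is homeomorphic to the wedge $\{|z|\le s\}$, through the map $(s,z)\mapsto(s,sz/\phi(s))$. Hence it is diffeomorphic to a closed half-plane. The closure of $\Om_{1,\rho}$ is diffeomorphic to $\ol D\times\RR$, so $\Om_{1,\rho}\times\RR^{N-3}$ proves (i). The domain $\Om_{0,\rho}$ proves (ii).
\end{proof}

\section{The case of subquadratic growth and proof of Theorem~\ref{MAIN-DUE}}\label{S:meeks}

In this section $\Om\subset\RR^N$ is an unbounded Serrin domain, and constants depend only on $N$. The first lemma collects standard consequences of Weinberger's method.

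\begin{lem}\label{lem:universal}
The maximum principle holds in $\Om$ for bounded subharmonic functions. Moreover,
$$P:=|\na u|^2-\frac2Nu\le1\ \text{ in }\Om,\qquad u_{\nu\nu}\ge\frac1N\ \text{ on }\Ga,$$
and $|\Om\cap B_1(x)|\ge c$ for every $x\in\ol\Om$.
\end{lem}

\begin{proof}
Let $x\in\Om$ and $d:=\operatorname{dist}(x,\Ga)$. The function $h(y):=-u(y)-(d^2-|y-x|^2)/(2N)$ is harmonic and nonnegative in $B_d(x)$. At a point of $\Ga\cap\pa B_d(x)$ it vanishes, with inner normal derivative $1-d/N$. So $d\le N$, and Harnack's inequality gives $h(x)\le2^{N-1}d$. Thus $|u(x)|\le Cd$, and both $u$ and $\na u$ are bounded.

The function $\sqrt{1+|x|^2}-Nu$ is positive and superharmonic, and tends to infinity with $|x|$. This gives the maximum principle. We apply it to the subharmonic function $P$, and get $P\le1$. Hence $0\le P_\nu=2u_{\nu\nu}-2/N$ on $\Ga$.

Finally, let $V(R):=|\Om\cap B_R(x)|$. Integrating $\De u=1$ gives $\mathcal H^{N-1}(\Ga\cap B_R(x))\le V+V'$ for almost every $R$. By the isoperimetric inequality, $cV^{1-1/N}\le V+2V'$. For small $R$ the term $V$ is absorbed in the left-hand side, and $V(R)\ge cR^N$ follows.
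\end{proof}

Next comes the analogue of the height estimate for constant mean curvature \cite{Se2,Me}.

\begin{lem}\label{lem:cap}
Let $H$ be an open half-space. Every bounded component of $\Om\cap H$ lies within distance $2N$ of $\pa H$.
\end{lem}

\begin{proof}
Let $H=\{x_N>0\}$, and let the component $\Om'$ have height $d$. Apply Serrin's moving planes \cite{Se} to $\Om'$, lowering $\{x_N=\lambda\}$ from $\lambda=d$. While $\lambda>d/2$, the reflected caps stay in $H$. If a critical position occurred in this range, Serrin's argument would show that a component of the cap and its reflection make up all of $\Om$. This is impossible, because $\Om$ is unbounded.

Hence $\pa_Nu\ge0$ on the closure of $\Om'':=\Om'\cap\{x_N>d/2\}$. The harmonic function $\psi:=(x_N-d/2)/N-\pa_Nu$ is nonpositive on the base of $\Om''$. On the rest of $\pa\Om''$ we have $\psi_\nu=\nu_N(1/N-u_{\nu\nu})\le0$. By the strong maximum principle and Hopf's lemma, $\psi\le0$. Since $|\na u|\le1$, we get $d/2\le N$.
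\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN-DUE}]
By \eqref{eq:growth} and the pigeonhole principle, there are $R_n\to\infty$ with
$$|\Om\cap\{R_n-1<|x|<R_n+1\}|=o(R_n).$$
A connected subset of $\ol\Om\cap\pa B_{R_n}$ of diameter $d$ contains the centres of at least $d/2$ disjoint unit balls. By Lemma~\ref{lem:universal}, all such subsets have diameter $o(R_n)$.

Let $E$ be a solid cylindrical end, with compact base $K$. For large $n$, the set $E\cap\pa B_{R_n}$ separates $K$ from a connected neighbourhood of infinity in $E$. Since $E$ is simply connected, it has the Phragm\'en--Brouwer property: a single component $S_n$ of that set already separates them. Let $E_n$ be the component of $E\setminus S_n$ containing $K$. It is bounded, and its boundary relative to $\ol\Om$ lies in $K\cup S_n$. Every point of $E$ belongs to $E_n$ for large $n$.

Let $H$ be an open half-space disjoint from $K\cup S_n$. Any component of $\Om\cap H$ that meets $E_n$ is contained in $E_n$, and so is bounded. By Lemma~\ref{lem:cap}, $E_n$ lies within distance $2N$ of the convex hull of $K\cup S_n$.

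Along a subsequence, the sets $S_n/R_n$ shrink to a unit vector $e$. The convex hulls then converge locally to $\operatorname{conv}(K)+[0,\infty)e$. Therefore $E$ lies within distance $2N+\operatorname{diam}K$ of a half-line of direction $e$.

Now suppose that $m=1$, or that $m=2$ and the two directions are not opposite. Then some unit vector $\xi$ has positive scalar product with the direction of each end. The sets $\Om\cap\{x\cdot\xi<\lambda\}$ are bounded, and their heights tend to infinity with $\lambda$. This contradicts Lemma~\ref{lem:cap}. So $m\ge2$. If $m=2$, the directions are opposite, and $\Om$ lies in a cylinder.
\end{proof}

\end{document}
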